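\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\calclayout

\newtheorem{dummy}{anything}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{remark}[dummy]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\Zq}{\bZ/q}
\newcommand{\La}{\Lambda}
\newcommand{\cW}{\mathcal W}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\bd}{\partial}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Def}{def}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Simple homotopy types of $2$-complexes and $4$-manifolds]
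{Simple homotopy types of minimal $2$-complexes and smooth $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite $2$-complexes with finite fundamental group can be homotopy equivalent
without being simple homotopy equivalent. By thickening such complexes we obtain
closed, smooth, orientable $4$-manifolds with finite fundamental group which are
smoothly $h$-cobordant but not simple homotopy equivalent. In both cases one
homotopy type can contain arbitrarily many simple homotopy types.
\end{abstract}

\maketitle

\section{Introduction}

By the work of J.~H.~C.~Whitehead \cite{Whitehead}, two finite $2$-complexes with
the same fundamental group $G$ and the same Euler characteristic become simple
homotopy equivalent after enough $2$-spheres are wedged on. The least possible Euler
characteristic is $1-\Def(G)$, where $\Def(G)$ is the deficiency of $G$, and a
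$2$-complex which attains it is called \emph{minimal}. For $G$ finite, Hambleton and
Kreck \cite[Theorem B]{HK} proved that the simple homotopy type of a non-minimal
$2$-complex $X$ is determined by $G$ and $\chi(X)$. Hambleton
\cite[Theorem A]{Hambleton} extended this to complexes satisfying Wall's
D2-conditions with $\chi(X)>1-\Def(G)$.

The minimal complexes are not covered by these theorems. They can have several
homotopy types (see \cite{Metzler76}, \cite{Browning}), and one would like to know
whether Whitehead torsion divides these types further. Latiolais \cite{Latiolais}
showed that it does not when $G$ is finite abelian. Metzler \cite{Metzler90} and
Lustig \cite{Lustig} found $2$-complexes which are homotopy equivalent but not
simple homotopy equivalent, and their examples have infinite fundamental groups. Our
first result answers the question for finite groups.

\begin{thma}
For every $N\geq 2$ there is a finite metabelian group $G$, and there are $N$ finite
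$2$-complexes with fundamental group $G$, such that
\begin{enumerate}
\item any two of the complexes are homotopy equivalent;
\item no two of them are simple homotopy equivalent.
\end{enumerate}
\end{thma}

For $N=2$ we can take $G=(\bZ/3)^5\wr C_{10}$, and the complexes are given by
explicit presentations. By \cite[Theorem B]{HK}, the complexes in Theorem A become
simple homotopy equivalent after wedging on one $2$-sphere.

The corresponding question for closed $4$-manifolds was raised in \cite{KPR}. Nagy,
Nicholson and Powell \cite{NNP} gave the first examples of closed even-dimensional
manifolds which are homotopy equivalent but not simple homotopy equivalent. These
have fundamental groups $\bZ\times C_m$. In dimension four they are topological
manifolds, and the smooth case was left open (see also \cite{KNV}, where it is
studied up to stabilization). Our main result settles the smooth case.

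\begin{thmb}
For every $N\geq 2$ there is a finite group $G$ with the following property. For
each $n\geq 4$ there are $N$ closed, connected, smooth $n$-manifolds in $\bR^{n+1}$
with fundamental group $G$, such that
\begin{enumerate}
\item any two of the manifolds are smoothly $h$-cobordant;
\item no two of them are simple homotopy equivalent.
\end{enumerate}
\end{thmb}

Being hypersurfaces, these manifolds are orientable and stably parallelizable. No
two of them are homeomorphic, by Chapman's theorem \cite{Chapman}. Thus smooth
$h$-cobordant $4$-manifolds need not be homeomorphic or $s$-cobordant, even when the
fundamental group is finite. I know of no earlier example of closed $4$-manifolds,
homotopy equivalent but not simple homotopy equivalent, which are smooth or which
have finite fundamental group.

\begin{remark}
Our invariant is a Reidemeister torsion over a finite quotient ring $\La$ of $\bZ G$,
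with homology bases taken from the homology of $G$. It is a version of the bias
invariant \cite{Metzler76} and of Lustig's torsion invariant \cite{Lustig}. The use
of doubles to carry such invariants from $2$-complexes to manifolds is due to Kreck
and Schafer \cite{KS}, and was developed by Hambleton and Nicholson \cite{HN}. That a
non-trivial module can determine the minimal Euler characteristic goes back to Swan
\cite{Swan}.

The main new ingredient is a family of wreath products for which the invariant is
defined over a large non-commutative ring, takes the value of any prescribed
invertible integral matrix, and is not absorbed by automorphisms of $G$. The
presentations save relators by combining them with commutators, in the spirit of
Harlander \cite{Harlander}.
\end{remark}

\begin{remark}
Theorems A and B concern uniqueness. They do not settle the existence question,
which is Wall's D2 problem for finite groups (see Section \ref{sec:D2}).
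\end{remark}

\section{Torsion and minimal $2$-complexes}\label{sec:complexes}

Let $H$ be a finite group with exactly one element $s$ of order two. Then $s$ is
central, and is fixed by $\Aut(H)$. Let $q\geq 3$ be odd, let $A$ be the free
$(\Zq)[H]$-module with basis $x_1,\dots,x_k$, and put
$$G=A\rtimes H=(\Zq)^k\wr H.$$
The idempotent $e=(1-s)/2$ of $(\Zq)[H]$ defines the finite ring
$$\La=e\,(\Zq)[H]\cong(\Zq)[H]/(1+s).$$
Let $\cW$ be the quotient of $K_1(\La)$, written additively, by the classes of the
elements of $(\Zq)^\times$ and of $H$. The group $\Aut(H)$ acts on $\cW$. For two
bases $b$, $b'$ of a free left $\La$-module, $[b'/b]\in\cW$ denotes the class of the
matrix expressing $b'$ in terms of $b$.

Put $h_j(G)=eH_j(A;\Zq)$. Then $h_0(G)=0$, and $h_1(G)=eA$ has the basis
$b_1=\{ex_1,\dots,ex_k\}$. The universal coefficient theorem gives a natural exact
sequence
\begin{equation}\label{eq:uct}
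0\to e\,\ext^2A\to h_2(G)\to eA\to 0,
\end{equation}
in which the map to $eA$ is the Bockstein. Choose a set $S$ containing one element
from each pair $\{h,h^{-1}\}$ with $h\in H\smallsetminus\{1,s\}$. Up to sign, the
$H$-orbits in the standard $\Zq$-basis of $\ext^2A$ are represented by
\begin{equation}\label{eq:wedges}
x_i\wedge hx_j\ \ (i<j,\ h\in H),\qquad
x_i\wedge hx_i\ \ (h\in S),\qquad
x_i\wedge sx_i .
\end{equation}
An element of the first or second kind generates a free $(\Zq)[H]$-summand. An
element of the third kind changes sign under $s$, and generates a summand isomorphic
to $\La$. Multiplying \eqref{eq:wedges} by $e$ therefore gives a $\La$-basis
$b_\wedge$ of $e\ext^2A$, with $k^2|H|/2$ elements. Let $b_2$ be the basis of
$h_2(G)$ formed by $b_\wedge$ and lifts of $b_1$. The choice of lifts does not affect
classes in $\cW$.

\begin{lemma}\label{lem:aut}
Every automorphism $\varphi$ of $G$ preserves $A$, and satisfies
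$$[\varphi_*b_1/b_1]=[\varphi_*b_2/b_2]\quad\text{in }\cW.$$
\end{lemma}

\begin{proof}
An element $h\neq 1$ of $H$ fixes at most $|A|^{1/2}$ elements of $A$. An abelian
subgroup of $G$ which is not contained in $A$ therefore has order at most
$|H|\,|A|^{1/2}$. This is less than $|A|$, since $|A|^{1/2}\geq 3^{|H|/2}>|H|$.
Hence $\varphi(A)=A$.

Let $\alpha$ be the induced automorphism of $H=G/A$. The maps $\varphi_*$ are
$\alpha$-semilinear, so they take bases to bases. By the naturality of
\eqref{eq:uct}, it is enough to show that $[\varphi_*b_\wedge/b_\wedge]=0$.

Write $\varphi|_A=\beta\circ\alpha'$, where $\alpha'(hx_i)=\alpha(h)x_i$ and $\beta$
is an automorphism of the $H$-module $A$. The map $\alpha'$ permutes the standard
basis of $\ext^2A$ up to sign. It changes $b_\wedge$ by a monomial matrix with
entries in $\pm H$, which is zero in $\cW$.

To deal with $\beta$, put $A_-=eA$ and $A_+=(1-e)A$. Then
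$$e\,\ext^2A\cong A_+\otimes_{\Zq}A_-$$
with the diagonal action of $H$, and $\beta$ acts as
$(\beta_+\otimes1)(1\otimes\beta_-)$, where $\beta_\pm$ is its restriction to
$A_\pm$. We have $A_\pm\cong\Ind_{\langle s\rangle}^H L_\pm$, where $L_\pm=(\Zq)^k$
with $s$ acting by $\pm1$. The isomorphism
$\Ind(L)\otimes U\cong\Ind(L\otimes\Res U)$ is natural in the $H$-module $U$. It
gives
$$A_+\otimes A_-\cong\La\otimes_{\Zq}(L_+\otimes\Res A_-),$$
and in this description $1\otimes\beta_-$ is represented by a matrix with entries in
$\Zq$. Its class comes from $K_1(\Zq)=(\Zq)^\times$, so it is zero in $\cW$.
Exchanging the two factors, we see that the same holds for $\beta_+\otimes 1$.
\end{proof}

A finite connected complex $Y$ is \emph{polarized} if an isomorphism
$\pi_1(Y)\cong G$ has been chosen. Let $\wh Y$ be the covering which corresponds to
$A$. Then $eC_*(\wh Y;\Zq)$ is a complex of free $\La$-modules, based by lifts of the
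cells, and we denote its homology by $h_*(Y)$. The classifying map
$c\colon\wh Y\to BA$ induces maps $c_*\colon h_j(Y)\to h_j(G)$, which are bijective
for $j\leq1$ and surjective for $j=2$.

We use the torsion of a based complex with free, based homology, with the conventions
of Milnor \cite[\S\S3--4]{Milnor}, and we take its image in $\cW$. It does not depend
on the lifts or orientations of the cells. It is preserved by simple homotopy
equivalences which respect the polarizations and the homology bases. Replacing the
homology bases $u_j$ by $u_j'$ adds $\sum(-1)^j[u_j'/u_j]$.

\begin{definition}
A polarized finite $2$-complex $Y$ is \emph{$\La$-minimal} if
$c_*\colon h_2(Y)\to h_2(G)$ is an isomorphism. In that case $\Delta(Y)\in\cW$ is the
torsion of $eC_*(\wh Y;\Zq)$ with respect to the homology bases $c_*^{-1}(b_1)$ and
$c_*^{-1}(b_2)$.
\end{definition}

\begin{lemma}\label{lem:invariance}
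Let $Y$ and $Y'$ be $\La$-minimal $2$-complexes. If there is a simple homotopy
equivalence $Y\to Y'$, which need not respect the polarizations, then
$\Delta(Y')=\alpha_*\Delta(Y)$ for some $\alpha\in\Aut(H)$.
\end{lemma}

\begin{proof}
A simple homotopy equivalence which respects the polarizations commutes with $c_*$,
and so preserves $\Delta$. It remains to find the effect of composing the
polarization of $Y$ with an automorphism $\varphi$ of $G$. By Lemma \ref{lem:aut},
the covering $\wh Y$ does not change, and $\varphi$ induces some $\alpha\in\Aut(H)$.
The module structure on the chain complex is twisted by $\alpha$, so its torsion with
respect to the old homology bases becomes $\alpha_*\Delta(Y)$. Under the new
classifying map, the old homology bases correspond to $\varphi_*b_j$ and the new ones
to $b_j$. The corrections in degrees $1$ and $2$ cancel by Lemma \ref{lem:aut}.
\end{proof}

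We now construct $\La$-minimal complexes. Write $[u,v]=uvu^{-1}v^{-1}$, and choose a
presentation
$$H=\langle\, s,y_1,\dots,y_d\mid [s,y_1],\dots,[s,y_d],\ r_1,\dots,r_\ell\,\rangle,
\qquad r_\ell=s^2,$$
in which the letter $s$ represents the involution. For each $h\in H$ choose a word
$w_h$ representing $h$, with $w_1=1$ and $w_s=s$. Fix $m\geq 1$, and from now on take
$k=m+2\ell$. Put
$$(\rho_1,\dots,\rho_k)=(\,\underbrace{1,\dots,1}_{m}\,,\ r_1,r_1,\ r_2,r_2,\ \dots,\
r_\ell,r_\ell).$$
We use the abbreviations ${}^hx_i=w_hx_iw_h^{-1}$ and $c_i=[x_i,{}^sx_i]$.

Let $B=(B_{ij})\in GL_m(\bZ H)$, with $B_{ij}=\sum_h B_{ij}(h)\,h$. Define $X_B$ to
be the $2$-complex of the presentation with generators
$s,y_1,\dots,y_d,x_1,\dots,x_k$ and the following relators:
\begin{enumerate}
\item[(R1)] $[s,y_a]$ for $1\leq a\leq d$;
\item[(R2)] $[x_i,{}^hx_j]$ for $i<j$ and $h\in H$, and $[x_i,{}^hx_i]$ for all $i$
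and $h\in S$;
\item[(R3)] $c_i\rho_i^{-1}$ for $1\leq i\leq k$;
\item[(R4)] $x_i^q$ for $i>m$, and, for $i\leq m$, the product (in any fixed order)
$$\prod_{j\leq m}\ \prod_{h\in H}\big(w_hx_j^qw_h^{-1}\big)^{B_{ij}(h)}.$$
\end{enumerate}
The words $r_a$ are not themselves relators. If they were, their $2$-cells would
carry spherical classes in $h_2$, and the complex would not be $\La$-minimal.

\begin{lemma}\label{lem:presentation}
The evident map $\pi_1(X_B)\to G$ is an isomorphism, and there is a homotopy
equivalence $X_B\to X_I$ which respects these polarizations.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group defined by (R1), (R2), (R3) and the relators $x_i^q$ for
$i>m$. We calculate in $\Gamma$.

If $j<i$, then $x_j$ commutes with $x_i$ and ${}^sx_i$ by (R2), and hence with $c_i$.
In particular $s^2=c_k$ commutes with $x_1,\dots,x_{k-1}$. If $j>i$, then conjugating
the relator $[x_i,{}^sx_j]$ by $s^{-1}$ shows that $x_j$ commutes with $s^{-1}x_is$.
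This element equals ${}^sx_i$, because $i<k$. Thus $x_j$ commutes with $c_i$ whenever
$j\neq i$.

By (R3), each $r_a$ is equal to $c_i$ for two different values of $i$. It follows
that $r_a$ commutes with every $x_j$. It also commutes with $s$, by (R1). Now let
$i>m$. Then $c_i=\rho_i$ commutes with $x_i$ and ${}^sx_i$, so
$$c_i^q=[x_i^q,{}^sx_i]=1 .$$
Since $s$ commutes with $c_i$, and $s^2=r_\ell$ commutes with $x_i$, we also have
$$c_i=sc_is^{-1}=[{}^sx_i,x_i]=c_i^{-1}.$$
As $q$ is odd, $c_i=1$. Therefore all the $r_a$ and all the $c_i$ are trivial in
$\Gamma$.

The relations of $H$ thus hold in $\Gamma$, and the remaining relators say that the
$H$-conjugates of the $x_i$ commute with one another, and that $x_i^q=1$ for $i>m$.
Hence
$$\Gamma=\big((\bZ H)^m\oplus(\Zq)[H]^{\,k-m}\big)\rtimes H .$$
The first $m$ relators in (R4) represent the elements $q\sum_jB_{ij}x_j$. Since $B$
is invertible, they generate the submodule $q(\bZ H)^m$, and the quotient of $\Gamma$
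is $G$.

Define $X_B\to X_I$ to be the identity on the $1$-skeleton and on all the $2$-cells
except these $m$. Map each of these by the disc which exhibits its relator as the
given product of conjugates of the $x_j^q$. This map is the identity on $\pi_1=G$. On
the cellular chains of the universal coverings it is the identity, apart from the
block $B$ in degree two. It is therefore a chain isomorphism, and the map is a
homotopy equivalence.
\end{proof}

\begin{lemma}\label{lem:torsion}
The complex $X_B$ is $\La$-minimal, and $\Delta(X_B)=-[B]$, where $[B]\in\cW$ is the
class of the image of $B$ in $GL_m(\La)$.
\end{lemma}

\begin{proof}
Let $X_0\subset X_B$ be the subcomplex given by $s,y_1,\dots,y_d$ and (R1), and let
$\wh X_0$ be its preimage in $\wh X_B$. Then $X_0$ is the product of the circle $s$
with a wedge of circles. The cells of the wedge filter $eC_*(\wh X_0;\Zq)$, and each
quotient has the form $\La\to\La$, with differential $\pm(s-1)=\mp2$. This complex is
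therefore acyclic, with torsion zero in $\cW$. So we may compute with the relative
complex $eC_*(\wh X_B,\wh X_0;\Zq)$, which is based by the $1$-cells $x_i$ and the
$2$-cells (R2)--(R4).

The differential of the relative complex vanishes. Indeed, each word ${}^hx_j$ lifts
to a closed loop in $\wh X_B$, so the commutators in (R2) and (R3) contribute nothing
to the boundary. The words $\rho_i$ lift to loops in $\wh X_0$, and the boundaries of
the cells (R4) are divisible by $q$. Thus the cells give bases of $h_1(X_B)$ and
$h_2(X_B)$, and we must compare their images with $b_1$ and $b_2$.

Choose the classifying map to be a map of pairs $(X_B,X_0)\to(BG,BH)$. The preimage
$E$ of $BH$ in $BA$ is contractible, so $H_j(BA,E;\Zq)=H_j(A;\Zq)$ for $j\geq1$. The
$1$-cells map to $b_1$. A cell in (R2) gives a torus in $BA$, which represents the
corresponding element of \eqref{eq:wedges} up to sign. For a cell in (R3), the loop
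$\rho_i$ bounds a disc in $E$. Adding this disc does not change the relative class,
and gives a torus representing $\pm x_i\wedge sx_i$. So the cells (R2) and (R3) map
to $b_\wedge$, up to signs. Finally, the Bockstein of the $i$-th cell in (R4) is
$\sum_jB_{ij}x_j$ for $i\leq m$, and $x_i$ for $i>m$.

The matrix of $c_*\colon h_2(X_B)\to h_2(G)$ is therefore block triangular, and up to
signs its diagonal blocks are $B$ and identity matrices. Hence $c_*$ is an
isomorphism and $\Delta(X_B)=-[B]$.
\end{proof}

\begin{proof}[The proof of Theorem A]
Take $H=C_5\times C_2=\langle y,s\mid[s,y],\,y^5,\,s^2\rangle$ and $m=1$, so that
$k=5$. Then $G$ is metabelian and $\La=(\Zq)[C_5]$. The element $u=y+y^{-1}-1$ is a
unit of $\bZ[C_5]$, with inverse $y^2+y^{-2}-1$. It has augmentation $1$. It has
infinite order, because its image under $y\mapsto e^{2\pi i/5}$ does not have
absolute value one.

Since $\La$ is commutative, we can take determinants. If $[u^j]=0$ in $\cW$, then
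$u^j=\lambda y^i$ in $\La$ for some $i$ and some $\lambda\in(\Zq)^\times$, and the
augmentation gives $\lambda=1$. For a fixed $j\neq0$ this is impossible when $q$ is
large. We can therefore choose $q$ so that $[u]$ has order at least $4N$ in $\cW$.
As $|\Aut(H)|=4$, the multiples of $[u]$ meet at least $N$ orbits of $\Aut(H)$.
Choose powers $u^j$ whose classes lie in $N$ different orbits. The complexes
$X_{u^j}$ are homotopy equivalent by Lemma \ref{lem:presentation}. No two are simple
homotopy equivalent, by Lemmas \ref{lem:invariance} and \ref{lem:torsion}.
\end{proof}

For $q=3$ we already have $[u]\neq0$, so $X_1$ and $X_u$ are not simple homotopy
equivalent. Their presentations have $7$ generators and $131$ relators. They differ
in just one relator, which is $x_1^3$ for $X_1$ and
$(yx_1^3y^{-1})(y^{-1}x_1^3y)x_1^{-3}$ for $X_u$.

\section{Doubles and the group $SK_1$}\label{sec:manifolds}

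We keep the notation of Section \ref{sec:complexes}, and fix $n\geq4$. We use the
following standard consequence of general position (compare \cite{KS}). Let $X$ be
the complex of a finite presentation, and let $f$ be a map from $X$ to the interior
of a smooth $(n+1)$-manifold. Then $f$ factors, up to homotopy, through a compact
codimension zero submanifold $V$ with a handle decomposition modelled on $X$. To
construct $V$, one embeds and thickens the $1$-skeleton, and then makes the $2$-cells
into disjoint embedded discs in its complement, which is possible since $n+1\geq5$.
The map $X\to V$ is a simple homotopy equivalence.

Apply this first to a constant map $X_I\to\bR^{n+1}$, to obtain
$V_I\subset\bR^{n+1}$. Then apply it to the homotopy equivalence $X_B\to X_I\to V_I$,
to obtain $V_B\subset V_I$. The \emph{double} of $X_B$ is the closed hypersurface
$M_B=\bd V_B$.

\begin{lemma}\label{lem:hcob}
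The manifold $M_B$ is connected, has fundamental group $G$, and is smoothly
$h$-cobordant to $M_I$.
\end{lemma}

\begin{proof}
Turning the handles upside down, we build $V_B$ from a collar on $M_B$ by attaching
handles of index at least $n-1\geq3$. Hence $M_B$ is connected and
$\pi_1(M_B)\cong\pi_1(V_B)=G$, and likewise for $M_I$. Let $Z$ be the closure of
$V_I\smallsetminus V_B$. The same handles build $V_I$ from $Z$, so
$\pi_1(Z)\cong\pi_1(V_I)$. Both boundary inclusions of $Z$ are therefore isomorphisms
on fundamental groups. By excision,
$$H_*(Z,M_B;\bZ G)\cong H_*(V_I,V_B;\bZ G)=0,$$
so $M_B\to Z$ is a homotopy equivalence. Poincar\'e--Lefschetz duality then gives
$H_*(Z,M_I;\bZ G)=0$, so $M_I\to Z$ is one too.
\end{proof}

The anti-automorphism $h\mapsto h^{-1}$ of $\La$ induces an involution
$a\mapsto\bar a$ of $K_1(\La)$ and of $\cW$, by conjugate transposition of matrices.
For a $\La$-module $U$, let $U^\vee=\Hom_{\Zq}(U,\Zq)$, with
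$(h\phi)(u)=\phi(h^{-1}u)$. Let $\tr\colon\La\to\Zq$ be the linear map with
$\tr(1)=1$ and $\tr(h)=0$ for $h\notin\{1,s\}$. A basis $b=\{u_i\}$ of $U$ has a dual
basis $b^\vee$, given by $u_j^\vee(\sum\lambda_iu_i)=\tr(\lambda_j)$. Changing $b$ by
a matrix changes $b^\vee$ by the inverse of its conjugate transpose, so
\begin{equation}\label{eq:dual}
[b'^{\,\vee}/b^\vee]=-\overline{[b'/b]} .
\end{equation}
The ring $\Zq$ is self-injective, so $eH^j(\wh Y;\Zq)=h_j(Y)^\vee$ for every
polarized complex $Y$, and similarly for $BA$.

Put $g_j=h_j(G)$ for $j=1,2$, and $g_j=0$ otherwise. For a closed, oriented,
polarized smooth $n$-manifold $M$, consider the maps
\begin{equation}\label{eq:ses}
0\to g_{n-j}^\vee\longrightarrow h_j(M)\longrightarrow g_j\to 0 .
\end{equation}
The first is $c^*$ followed by cap product with $[\wh M]$, and the second is $c_*$
(or zero, if $g_j=0$). They are $\La$-linear, because $H$ preserves the orientation
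of $\wh M$.

\begin{definition}
The manifold $M$ is \emph{$\La$-minimal} if \eqref{eq:ses} is exact for all $j$. In
that case $h_j(M)$ is based by the image of $b_{n-j}^\vee$ together with lifts of
$b_j$, where $b_j$ is empty for $j\neq1,2$. The resulting torsion of a smooth
triangulation is denoted by $\Delta(M)\in\cW$.
\end{definition}

Reversing the orientation only changes some signs, and does not affect $\Delta(M)$.

\begin{lemma}\label{lem:mfdinv}
If two $\La$-minimal $n$-manifolds $M$ and $M'$ are simple homotopy equivalent, then
$\Delta(M')=\alpha_*\Delta(M)$ for some $\alpha\in\Aut(H)$.
\end{lemma}

\begin{proof}
A homotopy equivalence which respects the polarizations commutes with the maps in
\eqref{eq:ses} up to sign. If it is simple, it therefore preserves $\Delta$. Now
compose the polarization of $M$ with $\varphi\in\Aut(G)$, as in the proof of Lemma
\ref{lem:invariance}. Put $a=[\varphi_*b_1/b_1]=[\varphi_*b_2/b_2]$. The old and new
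homology bases differ by $a$ in each of the degrees $1$ and $2$, and by $-\bar a$ in
each of the degrees $n-1$ and $n-2$, by \eqref{eq:dual}. (For $n=4$, both
contributions occur in degree $2$.) The alternating sum is zero, so the new torsion
is $\alpha_*\Delta(M)$.
\end{proof}

\begin{lemma}\label{lem:mfdtorsion}
The manifold $M_B$ is $\La$-minimal, and
$$\Delta(M_B)=-[B]+(-1)^n\,\overline{[B]}.$$
\end{lemma}

\begin{proof}
Write $V=V_B$ and $M=M_B$. By Lemma \ref{lem:torsion} and duality,
$$h_j(V)\cong g_j\qquad\text{and}\qquad
h_j(V,M)\cong h_{n+1-j}(V)^\vee\cong g_{n+1-j}^\vee .$$
Since $n+1\geq5$, these two modules are never both non-zero. The homology sequence of
$(V,M)$ thus breaks up into short exact sequences
$$0\to h_{j+1}(V,M)\to h_j(M)\to h_j(V)\to0 .$$
The formula $\bd(\phi\cap[\wh V])=\pm(\phi|_{\wh M})\cap[\wh M]$ identifies these
with \eqref{eq:ses}, up to sign. So $M$ is $\La$-minimal.

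Give $h_j(V)$ the basis $b_j$ and $h_j(V,M)$ the basis $b^\vee_{n+1-j}$, and let
$\Delta(V)$ and $\Delta(V,M)$ be the corresponding torsions. With these bases the
homology sequence has zero torsion. The sum formula \cite[Theorem 3.2]{Milnor} gives
$$\Delta(V)=\Delta(M)+\Delta(V,M).$$
We have $\Delta(V)=\Delta(X_B)=-[B]$. The torsion of $(V,M)$ can be computed from the
dual handle decomposition \cite[\S\S9--10]{Milnor}. Its chain complex is the dual of
$eC_*(\wh X_B;\Zq)$, with degree $j$ replaced by $n+1-j$. Its cell and homology bases
are the dual bases, up to factors in $(\Zq)^\times$. By \eqref{eq:dual}, it follows
that $\Delta(V,M)=(-1)^n\overline{\Delta(X_B)}$, and the formula follows.
\end{proof}

The unit $u$ used for Theorem A satisfies $\bar u=u$, so it gives $\Delta(M_u)=0$ for
$n=4$. We replace it by elements of $SK_1$. For a finite group $H$ and a prime $p$,
write $\bZ_p$ for the $p$-adic integers, and put
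\begin{align*}
SK_1(\bZ H)&=\ker\big(K_1(\bZ H)\to K_1(\bQ H)\big),\\
SK_1(\bZ_pH)&=\ker\big(K_1(\bZ_pH)\to K_1(\bQ_pH)\big).
\end{align*}
We need three results, all of which can be found in Oliver's book \cite{Oliver}.
\begin{enumerate}
\item[(K1)] For every finite group $H$, the map $SK_1(\bZ H)\to SK_1(\bZ_pH)$ is
surjective \cite[Theorem 3.9]{Oliver}.
\item[(K2)] For a finite $p$-group $P$ there is an isomorphism
$$SK_1(\bZ_pP)\cong H_2(P;\bZ)/H_2^{\rm ab}(P),$$
where $H_2^{\rm ab}(P)$ is generated by the images of the second homology groups of
the abelian subgroups of $P$ \cite[Theorem 8.6]{Oliver}. In particular,
$SK_1(\bZ_pP)$ is a finite $p$-group.
\item[(K3)] $K_1(\bZ_pP)\cong\varprojlim_a K_1\big((\bZ/p^a)[P]\big)$
\cite[Theorem 2.10]{Oliver}.
\end{enumerate}
The next construction is the usual way to make the quotient in (K2) non-zero (compare
\cite{Bogomolov}).

\begin{lemma}\label{lem:pgroup}
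For every odd prime $p$ and every $N\geq1$, there is a finite $p$-group $P$ such that
$SK_1(\bZ_pP)$ has an element of order $p^N$.
\end{lemma}

\begin{proof}
Let $U$ be the free $\bZ/p^{2N}$-module with basis $u_1,\dots,u_4$. Let
$\widetilde P=U\times\ext^2U$, with multiplication
$$(v,z)(v',z')=(v+v',\ z+z'+\tfrac12\,v\wedge v').$$
The commutator of these two elements is $(0,v\wedge v')$. The element
$\omega=u_1\wedge u_2+u_3\wedge u_4$ generates a central subgroup
$\langle\omega\rangle\cong\bZ/p^{2N}$. Put $P=\widetilde P/\langle\omega\rangle$.

Since $\langle\omega\rangle$ lies in the commutator subgroup of $\widetilde P$, the
five-term exact sequence gives a surjection $H_2(P;\bZ)\to\langle\omega\rangle$. The
subgroup $H_2^{\rm ab}(P)$ is generated by the torus classes of commuting pairs, and
such a class maps to the commutator of lifts, up to sign. This commutator has the
form $v\wedge v'=\lambda\omega$. Squaring in the exterior algebra gives
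$$0=2\lambda^2\,u_1\wedge u_2\wedge u_3\wedge u_4,$$
so $p^N$ divides $\lambda$. Hence $H_2(P;\bZ)/H_2^{\rm ab}(P)$ maps onto $\bZ/p^N$,
and (K2) applies.
\end{proof}

\begin{proof}[The proof of Theorem B]
Take $p=5$, and let $P$ be as in Lemma \ref{lem:pgroup}. For $1\leq j\leq N$ choose
$\sigma_j\in SK_1(\bZ_5P)$ of order $5^j$. By (K2) and (K3), we can choose a power
$q$ of $5$ such that $SK_1(\bZ_5P)$ injects into $K_1(R)$, where $R=(\Zq)[P]$.

Let $H=P\times C_4$, where $t$ generates $C_4$. Its only involution is $s=t^2$. The
ring $\bZ_5$ contains a square root $\zeta$ of $-1$. Hence $\bZ_5H$ is a product of
four copies of $\bZ_5P$, on which $t$ acts as $1$, $-1$, $\zeta$ and $-\zeta$. The
last two factors give
$$\La\cong R\times R,$$
and the involution of $\La$ interchanges them. The image $\Sigma$ of $SK_1(\bZ_5H)$
in $K_1(\La)$ is thus a product of two copies of $SK_1(\bZ_5P)$, which the involution
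interchanges.

We claim that $\Sigma$ injects into $\cW$. Let $H_{\rm ab}$ be the abelianization of
$H$, and let $\La'=(\Zq)[H_{\rm ab}]/(1+s)$. The determinant
$K_1(\La)\to(\La')^\times$ is trivial on $\Sigma$, because $\bZ_5[H_{\rm ab}]$ is a
subring of the commutative ring $\bQ_5[H_{\rm ab}]$. An element in the kernel of
$K_1(\La)\to\cW$ is the class of $\lambda h$, with $\lambda\in(\Zq)^\times$ and
$h\in H$. Suppose that $\lambda h$ maps to $1$ in $\La'$. This ring is free over
$\Zq$ on coset representatives for $\langle s\rangle$ in $H_{\rm ab}$, and $s=-1$ in
$\La$. It follows that $\lambda h$ is equal in $\La$ to an element of $[H,H]$. Its
class in $K_1(\La)$ is then zero, which proves the claim.

By (K1), for some $m$ there are matrices $B_1,\dots,B_N\in GL_m(\bZ H)$ such that
the class of $B_j$ in $K_1(\bZ_5H)$ is $\sigma_j$ in the factor $t=\zeta$, and zero
in the other three factors. Form the group $G$ and the complexes $X_{B_j}$ of Section
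\ref{sec:complexes} for these $H$, $q$ and $m$. None of these choices depends on $n$.

The doubles $M_{B_j}$ are smoothly $h$-cobordant by Lemma \ref{lem:hcob}. By Lemma
\ref{lem:mfdtorsion},
$$\Delta(M_{B_j})=\big(-\sigma_j,\ (-1)^n\bar\sigma_j\big)\in\Sigma\subset\cW ,$$
and this element has order $5^j$. The action of $\Aut(H)$ on $\cW$ preserves orders.
By Lemma \ref{lem:mfdinv}, no two of the $M_{B_j}$ are simple homotopy equivalent.
\end{proof}

\begin{remark}
The use of $SK_1$ cannot be avoided when $n$ is even. The torsion of a homotopy
equivalence between closed, oriented, even-dimensional manifolds satisfies
$\tau=-\bar\tau$. For $G$ finite, the group $\Wh(G)/SK_1(\bZ G)$ is torsion-free and
the involution acts trivially on it (see \cite[Chapter 7]{Oliver}). So $\tau$ lies in
$SK_1(\bZ G)$, and cannot be detected by torsion over a field.
\end{remark}

\section{The D2 problem for finite groups}\label{sec:D2}

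We end with the existence question. Wall's D2 problem asks whether a finite complex
which is cohomologically $2$-dimensional is homotopy equivalent to a finite
$2$-complex. Counterexamples have recently been given in \cite{OpenAI}, \cite{BBMN}
and \cite{Ivanov}. They all have infinite fundamental group, and nothing in this
paper decides the finite case.

A necessary condition for a positive answer over $G$ is the equality
$\mu_2(G)=1-\Def(G)$ (see \cite[\S1]{Hambleton}). Here Swan's invariant $\mu_2(G)$ is
the minimum of $f_2-f_1+f_0$ over all exact sequences
$$(\bZ G)^{f_2}\to(\bZ G)^{f_1}\to(\bZ G)^{f_0}\to\bZ\to0 .$$
The groups used above satisfy this condition.

\begin{proposition}
Let $G=(\Zq)^k\wr H$, with $k=m+2\ell$ as in Section \ref{sec:complexes}. Then
$$\mu_2(G)=1-\Def(G)=k^2|H|/2,$$
and the complexes $X_B$ are minimal.
\end{proposition}

\begin{proof}
Tensor an exact sequence as above with $\La$ over $\bZ G$. By Shapiro's Lemma, the
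resulting complex has homology $0$ in degree zero and $h_1(G)$ in degree one, and its
second homology maps onto $h_2(G)$. These two modules are free over the finite ring
$\La$, of ranks $k$ and $k+k^2|H|/2$. Comparing orders gives
$f_2-f_1+f_0\geq k^2|H|/2$. On the other hand, a count of cells shows that
$\chi(X_B)=k^2|H|/2$, and $\mu_2(G)\leq1-\Def(G)\leq\chi(X_B)$.
\end{proof}

\end{document}
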